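# Chiral, strongly inflexible, simply connected manifolds in every bordism class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Müllner proved that every oriented bordism class of dimension at least 3 contains a manifold with no self-map of degree −1. We show that every oriented bordism class of dimension $n\ge 8$ contains a *simply connected* manifold $X$ whose only self-mapping degrees are 0 and 1. Moreover, the maps from any fixed closed $n$-manifold to $X$ have only finitely many degrees. The bound 8 is optimal. More generally, for $k\ge2$ there are $(k-1)$-connected manifolds with these properties exactly when $n\ge 4k$. This also settles, in every degree, Gromov's question whether finite functorial semi-norms vanish on simply connected spaces.

## 1. Introduction

Manifolds are smooth, closed, connected and oriented unless stated otherwise. Coefficients are rational unless indicated. For $n$-manifolds $L$ and $X$, let $D(L,X)$ be the set of degrees of maps $L\to X$, and put $D(X)=D(X,X)$. The manifold $X$ is

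- *strongly chiral* if $-1\notin D(X)$;
- *inflexible* if $D(X)\subset\{-1,0,1\}$, and *flexible* otherwise;
- *strongly inflexible* if $D(L,X)$ is finite for every $L$.

### Previous results

Müllner [Mü, Theorems A and B] proved that every oriented bordism class of dimension $\ge3$ contains a strongly chiral manifold. He proved separately that simply connected strongly chiral manifolds exist in every dimension $\ge7$. His bordism theorem relies on the fundamental group. So does Weinberger's alternative proof, recorded in [Mü, §3], which uses hyperbolic manifolds.

For simply connected manifolds, the best results I know of are the following.

- Inflexible examples are due to Arkowitz and Lupton [AL], in dimensions 208 and 228. Crowley and Löh [CL] lowered the dimension to 64. In infinitely many dimensions they represented a *multiple* of each bordism class by an inflexible manifold. There are no inflexible examples in dimensions $\le 6$.
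- Amann [Am] constructed inflexible examples in all dimensions $\ge921$, examples with $D(X)=\{0,1\}$ in dimensions $235+8i$, and examples without self-maps of negative degree in all dimensions $\ge70$.
- Costoya, Méndez and Viruel [CMéV] constructed inflexible examples of arbitrarily high connectivity.
- The existence of a strongly inflexible example, in any dimension, is left open in [CL] and [CMuV]. Costoya, Muñoz and Viruel [CMuV] showed that almost all the known inflexible examples are not strongly inflexible.

The last problem is tied to a question of Gromov [Gr, 5.35]. A *finite functorial semi-norm* in degree $n$ assigns a finite-valued semi-norm to $H_n(T;\mathbb R)$ for every space $T$, in such a way that induced maps do not increase it. Must it vanish on simply connected spaces? This is Question 1.1(2) of [CL], where it is answered positively for $n\le6$ and left open for $n\geq 7$.

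### New results

**Theorem A.** *Let $n\ge8$, let $k=\lfloor n/4\rfloor$, and let $N$ be any $n$-manifold. There is a $(k-1)$-connected $n$-manifold $M$, bounding a parallelizable manifold, such that $X=N\#M$ satisfies:*

1. *$D(X)=\{0,1\}$;*
2. *$D(L,X)$ is finite for every $n$-manifold $L$.*

*The total Betti number of $M$ can be taken arbitrarily large.*

In these dimensions, every oriented bordism class contains a manifold with any prescribed finitely presented fundamental group. Connected sum with $M$ changes neither the class nor the group. Hence:

**Corollary B.** *Every oriented bordism class of dimension $n\ge8$ contains infinitely many homotopy types of simply connected, strongly inflexible manifolds $X$ with $D(X)=\{0,1\}$. The same holds with any finitely presented fundamental group in place of the trivial one.*

Since $\Omega_7^{SO}=0$, Müllner's 7-dimensional examples then show that every bordism class of dimension $\ge7$ contains a simply connected strongly chiral manifold. Corollary B itself fails in dimension 7, by the next theorem. That theorem also shows that the connectivity in Theorem A is optimal.

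**Theorem C.** *For integers $k,n\ge2$ the following are equivalent.*

- *(a) $n\ge4k$.*
- *(b) There is an inflexible $(k-1)$-connected $n$-manifold.*
- *(c) There is a strongly inflexible $(k-1)$-connected $n$-manifold $X$ with $D(X)=\{0,1\}$.*
- *(d) Some finite functorial semi-norm in degree $n$ is nonzero on some $(k-1)$-connected space.*

*In particular, Gromov's question has a positive answer in degree 7 and a negative answer in every degree $\ge8$.*

### Method and sources of ideas

We construct a nonzero cohomology class $[W]$ in a Sullivan algebra in which the partial derivatives of $W$ are exact. Its image is then constant along any family of morphisms. The morphisms to a fixed algebra of finite type form a real algebraic set, so $[W]$ has only finitely many images.

This parallels the use of rigid characteristic classes of representations by Brooks and Goldman [BG]. The non-vanishing of $[W]$ is analogous to Saito's theorem that an isolated hypersurface singularity which is not quasi-homogeneous is nonzero in its own Jacobian ring [Sa].

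Our $W$ is a signed sum of cup products and Massey products, indexed by the vertices of a bipartite graph. Incompatible weights as a source of inflexibility appear in [AL], and graphs were encoded in Sullivan algebras, in a different way, by Costoya and Viruel [CV]. We pass from spaces to manifolds by framed bordism and surgery, as in [Mü, §4].

Standard rational homotopy theory is taken from [FHT], and "cdga" means commutative differential graded algebra. In Sections 2–5 we fix $n\ge8$ and write
$$n=4k+r,\qquad 0\le r\le3,\qquad I=\{k,k+1,\dots,2k-1\}.$$

## 2. A labelled graph

A *product type* is a multiset of elements of $I$ with sum $n$. It has at least three elements, since $2(2k-1)<n$. Every integer $\ge k$ is a sum of elements of $I$, so every $a\in I$ occurs in some product type.

The *Massey type* consists of $3-r$ copies of $k$ and $r+1$ copies of $k+1$. It has four elements and sum $n+1$.

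**Lemma 1.** *There is a finite bipartite graph $\Gamma$ without multiple edges, with a label $|e|\in I$ on each edge, such that:*

- *the labels at each vertex form a product type or the Massey type;*
- *there is exactly one more black vertex than there are white vertices.*

*Proof.* Consider the abelian group with generators $g$ and $g_a$ ($a\in I$), and one relation $g=\sum_{a\in\sigma}g_a$ for each type $\sigma$. We claim that $g=0$.

Compare the Massey type with the product type having $4-r$ copies of $k$ and $r$ copies of $k+1$. This gives $g_{k+1}=g_k$.

For $k\le a\le2k-2$, the number $n-k-a-1$ is at least $k$, so it is the sum of a multiset $\tau$ in $I$. Comparing the product types $\tau\cup\{k+1,a\}$ and $\tau\cup\{k,a+1\}$ gives $g_{a+1}=g_a$. Thus all the $g_a$ are equal, and $g=4g_k$.

A product type with $j$ elements exists whenever $jk\le n\le j(2k-1)$. This holds for $j=3$ unless $n\in\{10,11\}$, and in those cases it holds for $j=5$. So $g=3g_k$ or $g=5g_k$. Hence $g_k=0$ and $g=0$.

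The claim means that there are integers $c_\sigma$ with
$$\sum_\sigma c_\sigma=1,\qquad \sum_\sigma c_\sigma\cdot(\text{multiplicity of }a\text{ in }\sigma)=0\quad\text{for all }a\in I.$$
Take $|c_\sigma|$ vertices with half-edges labelled by $\sigma$. Colour them black if $c_\sigma>0$ and white if $c_\sigma<0$. Match the black half-edges with white half-edges of the same label.

It remains to remove multiple edges. For each edge $bw$, with label $a$, choose a product type $(a_i)_{i\in\mathbb Z/j}$ containing $a$. Take a new complete bipartite graph $K_{j,j}$ and label its edge $(i,i')$ by $a_{i+i'}$. Choose an edge $b'w'$ in it with label $a$. Replace $bw$ and $b'w'$ by $bw'$ and $b'w$, both labelled $a$. The resulting graph has all the required properties. ∎

For example, when $n=8$ one can start with five black vertices of type $\{2,2,2,2\}$, four black vertices of type $\{2,3,3\}$, and eight white vertices of type $\{2,2,2,3\}$.

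Fix $\Gamma$. We speak of *product vertices* and *Massey vertices*, and write $b(e)$ and $w(e)$ for the black and white ends of an edge $e$.

## 3. A rigid cohomology class

For each edge $e$, take a closed generator $x_e$ of degree $|e|$. For each vertex $v$ we define a cocycle $\mu_v$ of degree $n$, and for each edge $e$ at $v$ a cocycle $\Delta_{v,e}$ of degree $n-|e|$.

**Product vertices.** Put $\mu_v=\prod_{e\ni v}x_e$, in some fixed order. Let $\Delta_{v,e}$ be the product of the factors other than $x_e$, with the sign for which $x_e\Delta_{v,e}=\mu_v$.

**Massey vertices.** Number the edges at $v$ as $e_i$, $i\in\mathbb Z/4$, and write $x_i=x_{e_i}$. Introduce four generators $y_i=y_{v,i}$ with
$$dy_i=x_ix_{i+1}.$$
Put
$$q_i=s_i\,y_ix_{i+2}x_{i+3}=s_i\,y_i\,dy_{i+2},$$
where the sign $s_i$ is chosen so that $dq_i=x_0x_1x_2x_3$. Then $s_{i+2}=(-1)^{(|y_i|+1)(|y_{i+2}|+1)}s_i$. By the Leibniz rule, any elements $a,b$ of degrees $|y_i|,|y_{i+2}|$ in any cdga therefore satisfy
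$$s_i\,a\,db-s_{i+2}\,b\,da=\pm d(ab).\tag{1}$$
In particular $q_i-q_{i+2}=\pm d(y_iy_{i+2})$.

Define the cocycle $\mu_v=q_1-q_0$. Define
$$\Delta_{v,e_i}=\pm y_{i+1}x_{i+3}\pm x_{i+1}y_{i+2},$$
with the signs determined by
$$x_i\Delta_{v,e_i}=(-1)^i(q_{i+1}-q_{i+2}).\tag{2}$$
The element $d\Delta_{v,e_i}$ is a multiple of $x_{i+1}x_{i+2}x_{i+3}$, and by (2) it is killed by $x_i$. Hence it is zero. Consequently
$$\Delta_{v,e_0}=\pm\big(y_1x_3-(-1)^{|x_1|}x_1y_2\big).\tag{3}$$

**The algebra.** For each edge, add a generator $p_e$ of degree $n-|e|-1$ with
$$dp_e=R_e:=\Delta_{b(e),e}-\Delta_{w(e),e}.$$
We obtain a finitely generated Sullivan algebra $S=\Lambda(x_e,y_{v,i},p_e)$. It contains the degree $n$ cocycle
$$W=\sum_{v\text{ black}}\mu_v-\sum_{v\text{ white}}\mu_v .$$

**Lemma 2.** *Let $\varphi:S\to C$ be a cdga morphism. Let $\theta:S\to C$ be a linear map of degree zero with $\theta d=d\theta$ and*
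$$\theta(ab)=\theta(a)\varphi(b)+\varphi(a)\theta(b).$$
*Then $\theta(W)$ is exact.*

*Proof.* Write $\equiv$ for equality modulo exact elements. We claim that for every vertex $v$,
$$\theta(\mu_v)\equiv\sum_{e\ni v}\theta(x_e)\varphi(\Delta_{v,e}).\tag{4}$$
At a product vertex this is the derivation rule.

At a Massey vertex, put
$$T_i=s_i\,\varphi(y_i)\,\theta(x_{i+2}x_{i+3})=s_i\,\varphi(y_i)\,d\theta(y_{i+2}).$$
Apply (1) with $a=\theta(y_i)$ and $b=\varphi(y_{i+2})$. This gives
$$\theta(q_i)=s_i\,\theta(y_i)\,d\varphi(y_{i+2})+T_i\equiv T_{i+2}+T_i .$$
Therefore $\theta(\mu_v)\equiv T_1+T_3-T_0-T_2$.

Now $T_j$ is the sum of the two terms obtained by applying $\theta$ to one $x$-factor of $q_j$ and $\varphi$ to the other factors. The monomials of $q_1+q_3-q_0-q_2$ that contain $x_i$ add up to $(-1)^i(q_{i+1}-q_{i+2})=x_i\Delta_{v,e_i}$. So the terms containing $\theta(x_i)$ add up to $\theta(x_i)\varphi(\Delta_{v,e_i})$. This proves (4).

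Summing (4) with signs gives
$$\theta(W)\equiv\sum_e\theta(x_e)\varphi(R_e)=\sum_e\theta(x_e)\,d\varphi(p_e).$$
This is exact because each $\theta(x_e)$ is closed. ∎

**Proposition 3.** *Let $C$ be a rational cdga that is finite-dimensional in each degree. As $\varphi$ ranges over all cdga morphisms $S\to C$, the class $[\varphi(W)]\in H^n(C)$ takes only finitely many values.*

*Proof.* It suffices to prove this for morphisms $S\to C\otimes\mathbb R$. Such a morphism is given by the images of finitely many generators, subject to polynomial equations expressing $d\varphi=\varphi d$. So the morphisms form a real algebraic set in a finite-dimensional vector space. Every real algebraic set is a finite union of connected smooth submanifolds [BCR, Proposition 2.9.10].

Along a smooth path $\varphi_t$ of morphisms, the derivative $\theta=\dot\varphi_t$ satisfies the hypotheses of Lemma 2. Hence $\frac{d}{dt}[\varphi_t(W)]=0$. So $[\varphi(W)]$ is constant on each of the finitely many submanifolds. ∎

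## 4. The manifolds

We now show that $[W]\ne0$ by mapping $S$ to an explicit finite-dimensional algebra. This algebra has some extra generators, which serve in Section 5 to distinguish the edges of $\Gamma$ from one another and from the cohomology of $N$.

### Tags

Fix the manifold $N$ and an integer $\beta\ge\max(n,\dim H^*(N))$. For each edge $e$, choose a product type $\{|e|,a_1,\dots,a_j\}$. Here $j\ge2$.

A *tag at $e$* is a family of new closed generators $u_1,\dots,u_j$ of degrees $a_1,\dots,a_j$. Its *tag monomial* is $x_eu_1\cdots u_j$. Different tags have disjoint sets of generators.

Order the edges. Attach so many tags to each that the total number $\ell_e$ of tag generators at $e$ satisfies
$$\ell_e>\beta+\sum_{e'<e}\ell_{e'}.\tag{5}$$
Let $U_e$ be the span of the tag generators at $e$, and let $U=\bigoplus_e U_e$.

### A finite-dimensional algebra

Let $B$ be the free cdga on the $x_e$, the $y_{v,i}$ and the tag generators, with the differentials given above. Define a linear functional $m:B\to\mathbb Q$, supported in degree $n$, as follows. It takes the value 1 on

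- $\mu_v$, for each product vertex $v$;
- $q_1$ and $q_3$, at each Massey vertex;
- each tag monomial.

It vanishes on every monomial not proportional to one of these. By the definitions and (2), for all $v$ and all $e\ni v$,
$$m(\mu_v)=1,\qquad m(x_e\Delta_{v,e})=1.\tag{6}$$
In particular, $m(W)=1$ by Lemma 1.

Let $J\subset B$ be the ideal generated by $B^{>n}$, the cocycles $R_e$, and the products $x_eU_{e'}$ and $U_eU_{e'}$ for $e\ne e'$. It is a differential ideal. Put $A=B/J$.

**Lemma 4.** *The functional $m$ vanishes on $dB$ and on $J$. The classes of the $x_e$ and of the tag generators form a basis of $\bigoplus_{0<i<2k}H^i(A)$.*

*Proof.* Give $B$ a multigrading in which the $x_e$ and the tag generators have independent multidegrees, and $y_{v,i}$ has the multidegree of $x_{e_i}x_{e_{i+1}}$. The differential preserves it. We use repeatedly that two distinct edges share at most one vertex.

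*Vanishing on $dB$.* In the multidegree of a tag monomial, or of $\mu_v$ for a product vertex $v$, there is no other monomial. In the multidegree of $\mu_v$ for a Massey vertex $v$, the monomials of degree $n-1$ are $y_0y_2$ and $y_1y_3$. Their differentials are $\pm(q_0-q_2)$ and $\pm(q_1-q_3)$, and $m$ kills both. In all other multidegrees $m$ is zero.

*Vanishing on $J$.* By definition, $m$ kills $B^{>n}$ and all multiples of $x_eU_{e'}$ and $U_eU_{e'}$ for $e\neq e'$. It remains to consider $PR_e$, where $P$ is a monomial.

The multidegree of $\Delta_{v,e}$ involves at least two edges at $v$. So $m(P\Delta_{v,e})\ne0$ forces $P\Delta_{v,e}$ to have the multidegree of $\mu_v$, and hence $P=x_e$. Finally, $m(x_eR_e)=1-1=0$ by (6).

*Low degrees.* In positive degrees below $2k$, the algebra $B$ is spanned by generators and $J$ is zero. Since $|R_e|\ge2k+1$, the space $J^{2k}$ is spanned by monomials containing a tag generator. All the $y_{v,i}$ have degree $\ge2k-1$. The differentials of those of degree $2k-1$ are distinct monomials in the $x_e$, so they are linearly independent in $A$. The last assertion follows. ∎

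By Sullivan's realization theorem and [FHT, Theorem 9.11], $A$ is a rational model of a finite $(k-1)$-connected CW complex $Y$. Identify $H^*(Y)=H^*(A)$. Lemma 4 gives classes
$$m\in H_n(Y),\qquad \omega=[W]\in H^n(Y),\qquad \langle\omega,m\rangle=1 .$$

**Proposition 5.** *For every finite CW complex $L$, the set $\{h^*\omega\mid h:L\to Y\}\subset H^n(L)$ is finite.*

*Proof.* Since $R_e=0$ in $A$, there is a cdga morphism $S\to A$ sending each $p_e$ to zero and the other generators to themselves. By the lifting lemma for Sullivan algebras [FHT, §12], there is a morphism $\psi:S\to A_{PL}(Y)$ with $[\psi(W)]=\omega$.

As $Y$ is simply connected, every map $L\to Y$ factors up to homotopy through the quotient of $L$ by its 1-skeleton. So we may assume that $L$ is simply connected. Its minimal model $C\to A_{PL}(L)$ is then finite-dimensional in each degree.

For each $h$, the morphism $A_{PL}(h)\circ\psi$ lifts up to homotopy to a morphism $\varphi:S\to C$, and $h^*\omega=[\varphi(W)]$. Apply Proposition 3. ∎

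### Construction of $M$ and proof of Theorem A(2)

By Serre's finiteness theorem, $\Omega^{\rm fr}_n$ is finite and $\Omega_n^{\rm fr}(Y)\otimes\mathbb Q\cong H_n(Y)$. So there are a framed null-bordant manifold $M$, a map $g:M\to Y$ and an integer $c>0$ with
$$g_*[M]=c\,m.$$
By framed surgery below the middle dimension [Kr, Proposition 4], we may make $g$ an $\lfloor n/2\rfloor$-connected map without changing its framed bordism class over $Y$.

Then $M$ is $(k-1)$-connected and bounds a parallelizable manifold. Since $2k\le\lfloor n/2\rfloor$, the map $g^*$ is an isomorphism in degrees $<2k$. Increasing $\beta$ makes the total Betti number of $M$ as large as we like.

Let $X=N\#M$. Let $\pi:X\to N\vee Y$ be the pinch map followed by $\mathrm{id}\vee g$, and let $h:X\to Y$ be $\pi$ followed by the collapse of $N$. For any map $f:L\to X$ of $n$-manifolds,
$$\langle(hf)^*\omega,[L]\rangle=c\deg f .$$
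By Proposition 5, $D(L,X)$ is finite. ∎

## 5. Self-maps of nonzero degree have degree one

For $z\in H^n(X)$ put $\int z=\langle z,[X]\rangle/c$, and extend $\int$ by zero to other degrees. We use the same symbols for classes on $N$ or $Y$ and for their pullbacks by $\pi$. On classes from $Y$ we have $\int=m$. The product of a positive-degree class from $N$ with one from $Y$ is zero.

Let $E=\bigoplus_{i\in I}H^i(X)$ and $E_N=\bigoplus_{i\in I}H^i(N)$. By Lemma 4,
$$E=\operatorname{span}(x_e)\oplus E_0,\qquad\text{where } E_0=U\oplus E_N .$$

For a subspace $F\subset E$, let $F^+\subset H^*(X)$ be the span of all nonempty products of elements of $F$. For $z\in E$, let $\rho_F(z)$ be the rank of the bilinear form
$$F\times F^+\to\mathbb Q,\qquad(\xi,P)\mapsto\int z\xi P .$$

For $u\in U$ and $\nu\in E_N$ we have
$$\rho_{E_0}\Big(\sum_e a_ex_e+u+\nu\Big)=\sum_{e:\,a_e\ne0}\ell_e+\rho_{E_N}(\nu).\tag{7}$$
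Indeed, the form splits into an $E_N$-block and a $U$-block, and the first has rank $\rho_{E_N}(\nu)$. In the second block, $u$ contributes nothing, because $m$ kills monomials in tag generators alone. If $\xi$ is a tag generator and $P$ is a monomial in tag generators, then $\int x_e\xi P\ne0$ exactly when $\xi$ belongs to a tag at $e$ and $P$ is the product $P_\xi$ of the other generators of that tag. The monomials $P_\xi$ are nonempty and pairwise distinct. This proves (7).

**Lemma 6.** *Let $\alpha$ be an automorphism of the graded algebra $H^*(X)$. Then $\alpha(E_0)=E_0$, and for each edge $e$,*
$$\alpha(x_e)=t_ex_e+u_e+\nu_e$$
*with $t_e\in\mathbb Q^\times$, $u_e\in U_e$, $\nu_e\in E_N$ and $\rho_{E_N}(\nu_e)=0$.*

*Proof.* The automorphism $\alpha$ multiplies $\int$ by a nonzero constant. So $\rho_F(\alpha z)=\rho_F(z)$ whenever $\alpha(F)=F$. This applies to $F=E$.

*Step 1: $E_0$ is invariant.* For $\nu\in E_N$ we have $\rho_E(\nu)\le\dim E_N\le\beta$. A tag generator $\xi$ occurs in only one monomial on which $m$ is nonzero, so $\rho_E(\xi)\le n\le\beta$. On the other hand, if $z\in E\setminus E_0$, then $\rho_E(z)\ge\rho_{E_0}(z)>\beta$ by (5) and (7). Hence $E_0$ is the span of the elements with $\rho_E\le\beta$, and it is invariant.

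*Step 2: $\alpha$ is diagonal modulo $E_0$.* Write $\alpha(x_e)=\sum a_{e'}x_{e'}+u_e+\nu_e$ with $u_e\in U$ and $\nu_e\in E_N$. By Step 1 and (7),
$$\ell_e=\sum_{e':\,a_{e'}\ne0}\ell_{e'}+\rho_{E_N}(\nu_e),\qquad 0\le\rho_{E_N}(\nu_e)\le\beta .$$
By (5), no edge $e'>e$ occurs in the sum, and $e$ itself must occur. So no other edge occurs, and $\rho_{E_N}(\nu_e)=0$. Put $t_e=a_e$.

*Step 3: $u_e\in U_e$.* Let $e'\ne e$. We have $\int x_ex_{e'}P=0$ for all $P\in E_0^+$. By Step 1, also $\int\alpha(x_e)\alpha(x_{e'})P=0$ for all such $P$.

Take $P=P_\xi$, where $\xi$ is a tag generator at $e'$. The only term of this integral that can be nonzero is $t_{e'}\int u_ex_{e'}P_\xi$. It equals $\pm t_{e'}$ times the coefficient of $\xi$ in $u_e$. So that coefficient is zero. ∎

### A Massey product calculation

Let $z_0,\dots,z_3$ be homogeneous cohomology classes of a space, with $z_iz_{i+1}=0$ for all $i\in\mathbb Z/4$. Define
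$$\kappa(z_0,z_1,z_2,z_3)=z_0\cdot\langle z_1,z_2,z_3\rangle ,$$
where the brackets denote the triple Massey product. This is a single class, because $z_0$ annihilates the indeterminacy $z_1H^*+H^*z_3$. It is natural, can be computed in any cdga model, and vanishes if one argument is zero. It is closely related to the Bianchi–Massey tensor of Crowley and Nordström [CN].

**Lemma 7.** *For each Massey vertex $v$ there is a sign $\varepsilon_v$ with the following property. For $i\in\mathbb Z/4$, let*
$$z_i=\lambda_ix_i+u_i+\nu_i\in H^{|e_i|}(X),\qquad \lambda_i\in\mathbb Q,\quad u_i\in U_{e_i},\quad \nu_i\in E_N .$$
*Suppose that $z_iz_{i+1}=0$ for all $i$ and that at least one $\nu_i$ is zero. Then*
$$\int\kappa(z_0,z_1,z_2,z_3)=\varepsilon_v\lambda_0\lambda_1\lambda_2\lambda_3 .$$

*Proof.* Put $z_i'=\lambda_ix_i+u_i\in A$. The relations of $A$ give $z_i'z_j'=\lambda_i\lambda_jx_ix_j$ for $i\ne j$. In particular, $z'_iz'_{i+1}=d(\lambda_i\lambda_{i+1}y_i)$.

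It follows that $\nu_i\nu_{i+1}=0$ in $H^*(X)$. The same then holds in $H^*(N)$, since the collapse $X\to N$ has degree one and so is injective on cohomology.

We can therefore compute $\kappa$ on $N\vee Y$ and pull it back by $\pi$. Its component on $N$ vanishes because some $\nu_i$ is zero. Its component on $Y$ is represented by
$$z_0'\big(\lambda_1\lambda_2\,y_1z_3'-(-1)^{|x_1|}\lambda_2\lambda_3\,z_1'y_2\big)
=\lambda_0\lambda_1\lambda_2\lambda_3\;x_0\big(y_1x_3-(-1)^{|x_1|}x_1y_2\big).$$
Now use (3) and (6). ∎

### Proof of Theorem A(1)

Let $f:X\to X$ have degree $\delta\ne0$. By Poincaré duality, $\alpha=f^*$ is injective, hence an automorphism of $H^*(X)$. It satisfies $\int\alpha(z)=\delta\int z$. With $t_e$ as in Lemma 6, we claim that
$$\prod_{e\ni v}t_e=\delta\qquad\text{for every vertex }v.\tag{8}$$

Let $v$ be a product vertex. By Lemma 6 and the relations of $A$,
$$\alpha(\mu_v)=\Big(\prod_{e\ni v}t_e\Big)\mu_v+\prod_{e\ni v}\nu_e .$$
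The last product has at least three factors, and $\rho_{E_N}(\nu_e)=0$, so its integral vanishes. Since $\int\mu_v=1$, we obtain (8).

Let $v$ be a Massey vertex. Lemma 6, applied to $\alpha^{-1}$, gives
$$\alpha^{-1}(x_0)=t_{e_0}^{-1}x_0+u+\nu,\qquad u\in U_{e_0},\quad\nu\in E_N .$$
So the quadruple $(\alpha^{-1}x_0,x_1,x_2,x_3)$ satisfies the hypotheses of Lemma 7. Its image $(x_0,\alpha x_1,\alpha x_2,\alpha x_3)$ does too: consecutive products still vanish, and the first entry has no component in $E_N$. By naturality of $\kappa$ under $f$,
$$\varepsilon_v\,t_{e_1}t_{e_2}t_{e_3}
=\int\kappa(x_0,\alpha x_1,\alpha x_2,\alpha x_3)
=\delta\int\kappa(\alpha^{-1}x_0,x_1,x_2,x_3)
=\delta\,\varepsilon_v\,t_{e_0}^{-1}.$$
This proves (8).

Every edge has one black end and one white end. Multiplying (8) over the vertices of each colour gives
$$\delta^{\#\text{black}}=\prod_et_e=\delta^{\#\text{white}} .$$
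The exponents differ by one, so $\delta=1$. The degrees 0 and 1 are realized by a constant map and the identity. This completes the proof of Theorem A. ∎

## 6. Sharpness and functorial semi-norms

A simply connected space has *positive weights* if its minimal Sullivan algebra has a second multiplicative grading, preserved by the differential, in which the generators have positive weight. We use the theorem that a simply connected closed manifold with positive weights is flexible ([Ma, Theorem A and §4]; see also [CMuV, Theorem 3.2]).

**Proposition 8.** *Let $k\ge2$ and $2\le n\le4k-1$. Every $(k-1)$-connected $n$-manifold $M$ has positive weights, and so is flexible.*

For $n\le4k-2$ this is a known consequence of formality. The proof below covers that range as well.

*Proof.* The minimal Quillen model of $M$ is a free graded Lie algebra $\mathbb L(V\oplus\mathbb Qz)$ with decomposable differential $\partial$ [FHT, §24]. Here $|z|=n-1$, and $V_{i-1}\cong H_i(M)$ for $0<i<n$. Thus $V$ lies in degrees from $k-1$ to $n-k-1$. For degree reasons, $\partial V$ and $\partial z$ lie in $\mathbb L(V)$.

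The quadratic part of $\partial$ is dual to the cup product. By Poincaré duality, the quadratic part of $\partial z$ is
$$\Omega=\tfrac12\sum_j[v_j,v_j^\#],$$
where $(v_j)$ and $(v_j^\#)$ are homogeneous bases of $V$ and the tensor $\sum v_j\otimes v_j^\#$ is graded antisymmetric.

We first arrange that $\partial z=\Omega$, by an argument of Stasheff [St]. Suppose that the shortest terms of $\partial z-\Omega$ have bracket length $\ell\ge3$. Their sum can be written as $\sum_j[P_j,v_j^\#]$, with $P_j$ of length $\ell-1$ and degree $|v_j|$. The automorphism given by $v_j\mapsto v_j-P_j$ and $z\mapsto z$ sends $\Omega$ to
$$\Omega-\sum_j[P_j,v_j^\#]+(\text{terms of length}>\ell).$$
Conjugating $\partial$ by it therefore removes the terms of length $\ell$ from $\partial z$, and $\partial$ stays decomposable. All generators have positive degree, so the process terminates.

*Case $n\le4k-2$.* For $v\in V$ we have $|\partial v|<3(k-1)$. So $\partial$ is purely quadratic. It preserves the weight which assigns $|a|+1$ to each generator $a$.

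*Case $n=4k-1$.* Call a homogeneous generator $v\in V$ *low* if $|v|\le2k-2$, and *high* otherwise. Give a low generator weight $|v|$, a high generator weight $|v|-1$, and $z$ weight $4k-4$. All these weights are positive, and $\partial$ preserves them:

- If $v$ is low, then $|\partial v|<2(k-1)$, so $\partial v=0$.
- If $v$ is high, then $|\partial v|\le3k-3$, so $\partial v$ involves only low generators. Its weight therefore equals its degree $|v|-1$.
- Each bracket in $\Omega$ has degree $4k-3$, so it pairs a low generator with a high one. Its weight is $4k-4$.

In both cases, the Chevalley–Eilenberg cochain algebra of the Quillen model is a model of $M$ with a weight grading that is positive in positive degrees. The usual inductive construction of its minimal model can be carried out with weight-homogeneous generators. Hence $M$ has positive weights. ∎

### Proof of Theorem C

Theorem A with $N=S^n$ gives (a)⇒(c), since $\lfloor n/4\rfloor\ge k$. The implication (c)⇒(b) is trivial, and (b)⇒(a) is Proposition 8.

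*(a)⇒(d).* Take $Y$, $\omega$ and $m$ from Section 4. The space $Y$ is at least $(k-1)$-connected. For any space $T$ and any $a\in H_n(T;\mathbb R)$, define
$$\|a\|=\sup\big\{\,|\langle h^*\omega,a\rangle|\ :\ h:T\to Y\big\}.$$
This is a functorial semi-norm. Every class $a$ is the image of a class on a finite complex, so $\|a\|<\infty$ by Proposition 5. Taking $h=\mathrm{id}_Y$ shows that $\|m\|\ge1$.

*(d)⇒(a).* Suppose that $n\le4k-1$. Let $T$ be $(k-1)$-connected and let $a\in H_n(T;\mathbb Q)$. We claim that a nonzero multiple of $a$ is represented by a flexible manifold.

If $n<2k$, the rational Hurewicz theorem represents a multiple of $a$ by a sphere. If $n\ge2k$, represent a multiple by a framed manifold. Make it $(k-1)$-connected by framed surgeries on spheres of dimension at most $k-1$. The map to $T$ extends over the traces of these surgeries because $T$ is $(k-1)$-connected. The resulting manifold is flexible by Proposition 8, which proves the claim.

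A finite functorial semi-norm vanishes on the fundamental class of a flexible manifold, and hence on $a$. Rational classes span $H_n(T;\mathbb R)$, so the semi-norm vanishes on all of $H_n(T;\mathbb R)$. ∎
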